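# The Complexity of Counting Each Permutation Pattern

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the time needed to count the copies of a fixed pattern in a permutation of length $n$. More generally, we study fixed linear combinations of pattern counts, or *rank statistics*. Dudek and Gawrychowski [2020] showed that counting patterns of length 4 is equivalent to counting 4-cycles in sparse graphs. We prove an equivalence of this kind for every rank statistic. Computing the statistic is equivalent, under deterministic near-linear time reductions, to counting the solutions of an explicit finite set of join queries.

We draw three consequences. First, every rank statistic is computable in near-linear time or is at least as hard as counting 4-cycles. For each $k\ge4$, eight patterns of length $k$ are of the first kind and all others are of the second. Second, counting patterns from any recursively enumerable set takes polynomial time if the set has bounded treewidth, and is #W[1]-hard otherwise. Third, all patterns of length 5 can be counted exactly in time $\tilde O(n^{5/3})$, and all patterns of length 6 in time $\tilde O(n^{7/4})$. Both bounds improve the state of the art. Both are optimal for combinatorial algorithms under the combinatorial clique hypothesis.

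## 1 Introduction

Let $\pi$ be a permutation of $[n]$ and let $\sigma$ be a permutation of $[k]$, called the *pattern*. A *copy* of $\sigma$ in $\pi$ is a set of $k$ entries of $\pi$ that appear in the same relative order as the entries of $\sigma$. We write $\#\sigma(\pi)$ for the number of copies. A *rank statistic* of order at most $k$ is a function
$$F=\sum_{1\le|\sigma|\le k}c_\sigma\,\#\sigma,\qquad c_\sigma\in\mathbb Q .$$
Up to normalization, Kendall's $\tau$, Spearman's $\rho$, and the independence tests of Hoeffding and of Bergsma and Dassios all have this form; see [EL21].

**Detection and approximate counting.** For fixed $\sigma$, one can decide in linear time whether a copy exists [GM14]. Ben-Eliezer, Mitrović and Srivastava [BMS26] gave a near-linear time $(1+\varepsilon)$-approximation of $\#\sigma$ for $k\le5$. They asked how approximate and exact counting compare in general, and what role width parameters play. Ben-Eliezer and Even [BE26] gave a randomized $\tilde O(n^{7/4})$-time approximation for $k=6$. Opler [Opl26] proved that approximation is W[1]-hard with parameter $k$.

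**Exact counting: short patterns.** Even-Zohar and Leng [EL21] used *corner trees* to count all patterns of length 3, and eight patterns of length 4, in near-linear time. They asked whether statistics outside the span of corner trees can be computed as quickly. Dudek and Gawrychowski [DG20] proved that counting any of the other sixteen patterns of length 4 is equivalent to counting 4-cycles in graphs with $n$ edges.

Beniamini and Lavee [BL25] obtained time $\tilde O(n^{7/4})$ for $k=5$ and $\tilde O(n^2)$ for $k=6,7$. Diehl and Verri [DV24] computed certain combinations of 5-patterns in time $\tilde O(n^{5/3})$. The best bound for all 5-patterns is $\tilde O(n^{2-2/(\omega+5)})$ [BE26], where $\omega$ is the matrix multiplication exponent.

**Exact counting: long patterns.** The *incidence graph* of $\sigma$ joins two entries if they are consecutive in position or in value. Its treewidth is denoted $\mathrm{tw}(\sigma)$, and $\#\sigma$ can be computed in time $n^{O(\mathrm{tw}(\sigma))}$ [AR08, BKM21]. Hardness is known for unrestricted patterns [BKM21], and for hereditary classes that contain suitably constructed patterns [Ber19, JOP21].

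Several lower bounds in this area rest on the 3SUM hypothesis or on the exponential time hypothesis. The former has been refuted [AV26], and a refutation of the latter has been announced (see [Koz26]). This is a further reason to look for equivalences, which need no hypothesis.

### 1.1 Our Results

The works above lead to the following question.

> *Given a pattern, or any rank statistic, what determines the time needed to compute it?*

Our main theorem answers it in terms of *join queries*. These are the hypergraph version of counting color-prescribed copies of a fixed graph in a sparse host graph; see Section 2.2.

**Theorem 1.1.** *From any rank statistic $F$ one can compute a finite set $\mathcal Q(F)$ of join queries (Definition 2.4) with the following property. Computing $F$ reduces to counting the solutions of the queries in $\mathcal Q(F)$, and each of these counting problems reduces to computing $F$. The reductions are deterministic and take near-linear time.*

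*In particular, for every $\gamma\ge1$, the statistic $F$ is computable in time $\tilde O(n^\gamma)$ if and only if every query in $\mathcal Q(F)$ can be counted in time $\tilde O(m^\gamma)$ on instances of size $m$.*

The first consequence locates the boundary of near-linear time. For $k\ge4$, take the four patterns obtained from $12\cdots k$ by optionally swapping the first two entries and optionally swapping the last two. Let $E_k$ consist of these patterns and their four reversals.

**Theorem 1.2.**

*(a) If every query in $\mathcal Q(F)$ is acyclic, then $F$ is computable in time $\tilde O(n)$. Otherwise, counting 4-cycles in $n$-edge graphs reduces to $F$ in near-linear time.*

*(b) Let $k\ge4$. The eight patterns in $E_k$ can be counted in time $\tilde O(n)$. Counting 4-cycles reduces in near-linear time to counting any other pattern of length $k$.*

For each order, the condition in (a) is an explicit finite system of linear equations in the coefficients $c_\sigma$. If 4-cycles cannot be counted in near-linear time, this system describes exactly the near-linear rank statistics. Under the same assumption, the separation of [BMS26] between approximate and exact counting holds for exactly 112 of the 120 patterns of length 5.

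The second consequence is a converse to the treewidth algorithm. It applies to each individual pattern, so it needs no closure assumption on the set of patterns.

**Theorem 1.3.** *There is a constant $c$ such that for every pattern $\sigma$ of treewidth $t\ge2$ there is a graph $H$ of treewidth $\Omega(t/\log^c t)$ for which counting color-prescribed copies of $H$ reduces to $\#\sigma$ in near-linear time.*

*Moreover, let $\mathcal C$ be a recursively enumerable set of patterns. Computing $\#\sigma(\pi)$, given $\sigma\in\mathcal C$ and $\pi$, takes polynomial time if $\mathcal C$ has bounded treewidth. Otherwise it is #W[1]-hard with parameter $|\sigma|$, under parameterized Turing reductions.*

The third consequence is algorithmic.

**Theorem 1.4.** *Every pattern of length 5 can be counted deterministically in time $\tilde O(n^{5/3})$, and every pattern of length 6 in time $\tilde O(n^{7/4})$.*

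*Conversely, let $0<\varepsilon<1/2$. An $O(n^{5/3-\varepsilon})$-time algorithm for $\#31254$ would count 5-cliques in $N$-vertex graphs in time $O(N^{5-3\varepsilon})$. An $O(n^{7/4-\varepsilon})$-time algorithm for $\#135246$ would count 7-cliques in time $O(N^{7-4\varepsilon})$.*

The first bound improves on [BE26] even if $\omega=2$. The second breaks the quadratic bound of [BL25], and gives exact answers in the time that [BE26] needs for approximate ones. Neither the algorithms nor the reductions use fast matrix multiplication. Hence both exponents are optimal for combinatorial algorithms, unless such algorithms can detect cliques polynomially faster than brute force.

### 1.2 Our Techniques

#### 1.2.1 Expanding an order into equalities (Section 3)

We view the left-to-right order of $k$ labelled points as a word, and follow this word through a radix sort. Exchanging two adjacent items $A,B$ before a stable sort matters only if their keys are equal. In that case the result changes by the commutator $AB-BA$. Repeating this step writes the word as a polylogarithmic number of products of nested commutators. Each product is guarded by equality tests, and these tests form a join query.

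In the other direction, we encode an instance of a query as a permutation and sum, with signs, over the two orders of every commutator. All non-solutions cancel. The same coefficient appears in both directions, so the algorithm uses a query exactly when that query reduces to the statistic.

This argument generalizes [DG20], which also combines dyadic intervals with signed sums over perturbed point sets. Related passages between order and equality constraints appear in [DKPW20, ACKO22]. The commutator step is the standard straightening rule for free Lie algebras [Reu93]. The form of Theorem 1.1 is modelled on the theorem of Curticapean, Dell and Marx [CDM17] that a combination of homomorphism counts is as hard as its hardest term.

#### 1.2.2 Finding hard queries through griddings (Sections 4 and 5)

The coefficient of a query is an alternating sum and may vanish. For a single pattern, we rule out cancellation for a large family of queries. Cut the pattern into columns and rows in any way, and form the bipartite graph of nonempty cells. We show that counting this graph always reduces to counting the pattern. A $2\times2$ gridding gives Theorem 1.2(b). For Theorem 1.3, we find a gridding that retains almost all of the treewidth.

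#### 1.2.3 Small queries (Section 6)

After simplification, every query arising from at most six points reduces to a cycle or belongs to one further family. We count both kinds by splitting values according to their degrees.

### 1.3 Discussion

**Approximate counting.** Our lower bounds rely on cancellation, so they do not apply to approximation. They settle the exact side of the comparison proposed in [BMS26], and leave the following question.

**Question 1.5.** Is approximate counting W[1]-hard on every recursively enumerable set of patterns of unbounded treewidth?

**Numerical exponents.** Theorem 1.1 identifies the exponent of a statistic with that of its hardest query. The exponents of queries are themselves open, already for the 4-cycle. We also do not know whether all 7-patterns can be counted in truly subquadratic time. This is now a question about finitely many explicit queries.

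## 2 Preliminaries

We use the Word RAM model. Unless stated otherwise, patterns, statistics and queries are fixed, and the factors hidden in running times may depend on them.

We write $P\preceq\mathcal P$ if instances of $P$ of size $m$ can be solved deterministically in time $\tilde O(m)$ with polylogarithmically many calls, each of size $O(m)$, to the problem or problems $\mathcal P$. This relation is transitive.

### 2.1 Kernels of a rank statistic

We identify $\pi$ with the point set $\{(i,\pi(i))\}$. A *word* is a listing of $[k]$ in some order. For words $u,v$, let $\mathrm{pat}(u,v)$ be the pattern formed by $k$ labelled points whose left-to-right order is $u$ and whose bottom-to-top order is $v$.

A *kernel* of order $k$ is a rational-valued function $h$ on patterns of length $k$. We put $h(u,v)=h(\mathrm{pat}(u,v))$ and extend this bilinearly to formal linear combinations of words.

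Let $p=(p_1,\dots,p_k)$ be a tuple of points of $\pi$, with repetitions allowed. Let $u(p)$ and $v(p)$ list the indices by $x$-coordinate and by $y$-coordinate, with ties broken by index. Define
$$V_h(\pi)=\sum_{p\in\pi^k}h\big(u(p),v(p)\big).$$

**Lemma 2.1.** *Every rank statistic $F=\sum c_\sigma\#\sigma$ of order at most $k$ has a unique expansion $F=V_{h_1}+\dots+V_{h_k}$, where $h_j$ is a kernel of order $j$. The kernels are computable, and $h_k(\sigma)=c_\sigma/k!$.*

*Proof.* Let $h$ have order $k$. Tuples of distinct points contribute $k!\sum_\sigma h(\sigma)\#\sigma$ to $V_h$. The tuples whose entries form a given set of fewer than $k$ points contribute an amount that depends only on the pattern of that set. Together, these contributions form a statistic of order at most $k-1$. The functions $\#\sigma$ are linearly independent, as one sees by evaluating a combination at a shortest pattern in its support. The lemma follows by induction on $k$. ∎

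### 2.2 Join queries

A *query* $Q$ consists of finitely many *variables* and a sequence of *atoms*. Each atom is a set of variables, and every variable lies in some atom. An *instance* gives each atom $i$ a list $R_i$ of *records*, where a record assigns a value to each variable of the atom. Repeated records are allowed. The *size* $m$ is the total number of records.

A *solution* chooses one record from each list so that the chosen records agree on all shared variables. The problem $\#Q$ is to count the solutions.

We also allow records to carry nonnegative integer weights bounded by $m^{O(1)}$. A solution then counts with the product of its weights. By merging equal records and splitting the weights into binary digits, this version reduces to unweighted instances without repeated records. We call such instances *plain*.

A graph $H$ without isolated vertices is a query whose atoms are its edges. On plain instances, $\#H$ counts color-prescribed copies of $H$ in an $m$-edge graph. Counting 4-cycles in an ordinary graph reduces to $\#C_4$: count the closed walks of length four, and correct for the degenerate ones using the degrees.

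Two simplifications take time $\tilde O(m)$.

- A variable that lies in only one atom can be *forgotten*.
- An atom $i$ contained in another atom $j$ can be *absorbed* into it. We multiply the weight of each record of $j$ by the total weight of the matching records of $i$.

A query is *acyclic* if these steps reduce it to one atom. Acyclic queries can thus be counted in time $\tilde O(m)$. For example, a query is acyclic if its atoms can be ordered so that every variable occupies an interval. The *primal graph* of a query joins two variables if they share an atom.

**Lemma 2.2** ([BFMY83]). *A query is acyclic if and only if its primal graph has no induced cycle of length at least 4 and every clique of the primal graph is contained in an atom.*

We use the standard method of embedding one problem in another [Mar10, FKZ23]. An *embedding* of a graph $G$ in $Q$ assigns to each vertex $g$ a nonempty set $\beta(g)$ of variables that is connected in the primal graph. An atom *sees* $g$ if it meets $\beta(g)$. We require that the two ends of each edge of $G$ are seen by a common atom.

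**Lemma 2.3.** *Suppose that $G$ embeds in $Q$ and each atom sees at most $r$ vertices. Then a plain instance of $\#G$ with at most $N$ values per vertex can be turned into a plain instance of $\#Q$ of size $O(N^r)$ with the same number of solutions. If each atom sees at most one vertex or exactly two adjacent vertices, then $\#G\preceq\#Q$.*

*Proof.* A variable $z$ stores the values of all $g$ with $z\in\beta(g)$. Each atom lists the assignments to the vertices it sees that satisfy all edges of $G$ among them. Since $\beta(g)$ is connected, all records in a solution give $g$ the same value. Every edge is checked by some atom, so solutions correspond bijectively. Under the last hypothesis each list has $O(m)$ records and is read off directly from the input. ∎

### 2.3 Forest queries

A *forest* on $[k]$ is a sequence of rooted binary trees, with ordered children, whose leaves are labelled bijectively by $[k]$. A tree may be a single leaf. By a *node* we always mean an internal node, and we describe a node by the set of leaves below it.

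Each forest $S$ defines a signed sum of words $\langle S\rangle$. For a leaf put $\langle i\rangle=i$. For a tree with subtrees $A$ and $B$ put
$$\langle(A,B)\rangle=\langle A\rangle\langle B\rangle-\langle B\rangle\langle A\rangle,$$
where the product is concatenation. For a forest, multiply the expressions of its trees in order.

Equivalently, for a set $s$ of nodes, let $S^s$ be obtained by exchanging the two children of every node in $s$. Let $w(S^s)$ list its leaves from left to right. Then
$$\langle S\rangle=\sum_s(-1)^{|s|}\,w(S^s).\tag{1}$$

For two forests $S,T$ on $[k]$, the *forest query* $Q(S,T)$ has one variable for each node of $S$ and one for each node of $T$. It has $k$ atoms, and atom $i$ consists of the ancestors of leaf $i$ in the two forests. For example, separating trees by bars, $S=(1,2)\mid(3,4)$ and $T=(1,3)\mid(2,4)$ give the query $C_4$.

**Definition 2.4.** Let $F=V_{h_1}+\dots+V_{h_k}$. Then
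$$\mathcal Q(F)=\big\{\,Q(S,T)\ :\ j\le k,\ \ S,T\text{ forests on }[j],\ \ h_j(\langle S\rangle,\langle T\rangle)\ne0\,\big\}.$$

## 3 All Rank Statistics via Commutators

We first derive Theorem 1.1 from two lemmas, and then prove the lemmas in Sections 3.2 and 3.3.

### 3.1 Proof of Main Theorem

**Lemma 3.1.** *For every kernel $h$ of order $k$, we have $V_h\preceq\{\#Q(S,T): h(\langle S\rangle,\langle T\rangle)\neq0\}$.*

**Lemma 3.2.** *Let $F=V_{h_1}+\dots+V_{h_k}$, and let $S,T$ be forests on $[k]$ with $h_k(\langle S\rangle,\langle T\rangle)\ne0$. An unweighted instance of $\#Q(S,T)$ of size $m$ can be solved in time $2^{O(k)}m\log m$, plus at most $8^k$ evaluations of $F$ on permutations of length at most $m$.*

*Proof of Theorem 1.1.* Applying Lemma 3.1 to each kernel reduces $F$ to $\mathcal Q(F)$.

For the converse, use induction on $k$. By Lemma 3.2, the queries contributed by $h_k$ reduce to $F$. Lemma 3.1 then gives $V_{h_k}\preceq F$, and so $F-V_{h_k}\preceq F$. This statistic has order at most $k-1$ and kernels $h_1,\dots,h_{k-1}$. By induction, all remaining queries reduce to it, and hence to $F$. ∎

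### 3.2 From Statistics to Queries

Let $x=(x_1,\dots,x_k)$ be a tuple of $L$-bit strings. Let $u(x)$ list the indices in lexicographic order of their strings, with ties broken by index.

A *test for a forest $S$* is the indicator of a conjunction of conditions of two kinds:

1. any number of conditions that prescribe one bit of one string $x_i$;
2. for each node $z$ of $S$, the condition that the strings $x_i$ with $i\in z$ share their first $d_z$ bits, for some given $d_z\ge0$.

**Lemma 3.3** (Sorting identity). *In time polynomial in $L$ one can list $O(L^{k-1})$ forests $S_a$, with a test $\chi_a$ for each, such that for all $x$,*
$$u(x)=\sum_a\chi_a(x)\,\langle S_a\rangle .$$

For $k=2$, the identity says that $u(x)$ is $12$, plus $21-12$ if at the first differing bit $x_1$ has a one and $x_2$ has a zero.

*Proof.* Call $x$ *$d$-compatible* with a forest $S$ if, within each tree, the strings at the leaves share their first $d$ bits. For such $x$, sort the trees stably by these prefixes, and let $Z_d(S)$ be the expression $\langle\cdot\rangle$ of the sorted forest. Then $Z_0(S)=\langle S\rangle$ and $u(x)=Z_L(1\mid 2\mid\dots\mid k)$. We use two identities.

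*Swapping.* Let the tree $A$ immediately precede the tree $B$ in $S$. Obtain $S'$ by exchanging them, and $S''$ by replacing them with the single tree $(A,B)$. If $x$ is $e$-compatible with $S$, then
$$Z_e(S)-Z_e(S')=\begin{cases}Z_e(S'')&\text{if $A$ and $B$ have the same $e$-bit prefix,}\\0&\text{otherwise.}\end{cases}\tag{2}$$
Indeed, if the prefixes differ, the two stable sorts give the same result. If they agree, then $A$ and $B$ remain adjacent after sorting, in the place that $(A,B)$ takes when $S''$ is sorted.

*Radix sorting.* Suppose that $S$ has $r$ trees and $x$ is $(e+1)$-compatible with $S$. Let $b\in\{0,1\}^r$ list the $(e+1)$-st bits of the trees, and let $S[b]$ be $S$ stably sorted by these bits. Then
$$Z_{e+1}(S)=Z_e(S[b]).\tag{3}$$

We now prove the following by induction on $r$. For every $d\le L$, on tuples $d$-compatible with $S$, the expression $Z_d(S)$ is a sum of $O(L^{r-1})$ terms $\chi\langle\hat S\rangle$. Here $\hat S$ contains the trees of $S$ as subtrees, and $\chi$ consists of bit conditions and one prefix condition for each new node.

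For $r=1$ we have $Z_d(S)=\langle S\rangle$. For $r>1$, telescoping and (3) give
$$Z_d(S)=\langle S\rangle+\sum_{e=0}^{d-1}\ \sum_{b\in\{0,1\}^r}\mathbf 1[\text{the $(e+1)$-st bits are }b]\,\big(Z_e(S[b])-Z_e(S)\big).$$
For each $b$, fix a sequence of at most $r^2$ adjacent swaps leading from $S[b]$ to $S$. By (2), the last difference is a sum of at most $r^2$ terms. Each term is some $Z_e(S'')$ multiplied by a prefix condition for the one new node of $S''$. The forest $S''$ has $r-1$ trees, and $x$ is $e$-compatible with it whenever that condition holds. Applying the induction hypothesis to these $O(L)$ terms completes the induction.

The lemma is the case $S=1\mid\dots\mid k$ and $d=L$. The recursion lists the terms explicitly. ∎

*Proof of Lemma 3.1.* Write the coordinates with $L=O(\log n)$ bits and apply Lemma 3.3 on both axes. Let $x(p)$ and $y(p)$ be the tuples of coordinates of $p$. By bilinearity,
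$$V_h(\pi)=\sum_{a,a'}h(\langle S_a\rangle,\langle S_{a'}\rangle)\sum_{p\in\pi^k}\chi_a(x(p))\,\chi_{a'}(y(p)).$$
Each inner sum is an instance of $\#Q(S_a,S_{a'})$ of size at most $kn$. The list $R_i$ has one record for each point that satisfies the bit conditions on index $i$. This record assigns to each ancestor $z$ of $i$ the first $d_z$ bits of the relevant coordinate.

There are $O(\log^{2k-2}n)$ inner sums, and we evaluate only those with a nonzero coefficient. ∎

### 3.3 From Queries to Statistics

*Proof of Lemma 3.2.* We may assume that the values in the lists $R_1,\dots,R_k$ are integers.

**The permutations.** Fix a set $s$ of nodes of $S$. Suppose that leaf $i$ lies in the $j$-th tree of $S$ and has ancestors $z_1,\dots,z_d$, starting from the root. Give each record $\rho\in R_i$ the key
$$\big(j,\ \rho(z_1),\ b_1,\ \rho(z_2),\ b_2,\ \dots,\ \rho(z_d),\ b_d\big),$$
where $b_\ell=0$ if $i$ lies under the left child of $z_\ell$ in $S^s$, and $b_\ell=1$ otherwise.

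Sort all $m$ records lexicographically by key. A comparison between records of different lists is decided by the tree index or, at the latest, by the bit of the lowest common ancestor. Ties within a list are broken arbitrarily. The rank of a record is its $x$-coordinate.

Define $y$-coordinates in the same way from $T$ and a set $t$ of its nodes. This gives a permutation $\pi_{s,t}$ whose points are the records.

**One record from each list.** For $\boldsymbol\rho=(\rho_1,\dots,\rho_k)\in R_1\times\dots\times R_k$, let $u_s(\boldsymbol\rho)$ and $v_t(\boldsymbol\rho)$ be the two orders of these records in $\pi_{s,t}$. For $I\subseteq[k]$, let $\pi_{s,t}[I]$ keep only the lists indexed by $I$. Then
$$\sum_{I\subseteq[k]}(-1)^{k-|I|}F(\pi_{s,t}[I])=k!\sum_{\boldsymbol\rho}h_k\big(u_s(\boldsymbol\rho),v_t(\boldsymbol\rho)\big),\tag{4}$$
because a set of at most $k$ points survives the inclusion–exclusion exactly when it meets every list.

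**Cancellation.** We claim that
$$\sum_s(-1)^{|s|}u_s(\boldsymbol\rho)=\begin{cases}\langle S\rangle&\text{if the records of $\boldsymbol\rho$ agree on every node of $S$,}\\0&\text{otherwise.}\end{cases}\tag{5}$$
If the records agree, then $u_s(\boldsymbol\rho)=w(S^s)$, and (5) is (1).

Otherwise, call a node $z$ *broken* if the records $\rho_i$ with $i\in z$ disagree on $z$ or on an ancestor of $z$. A broken node exists. Choose one, $z$, with no broken child. The records under either child of $z$ agree among themselves on $z$ and all its ancestors. Since $z$ is broken, every record under one child disagrees with every record under the other child on one of these variables.

Now toggle the membership of $z$ in $s$. This changes only the bit that follows the value of $z$ in the keys. That bit could decide a comparison only between records under different children of $z$. Among the records of $\boldsymbol\rho$, all such comparisons are decided earlier in the key. So $u_s(\boldsymbol\rho)$ is unchanged while the sign is reversed, and the terms cancel in pairs. This proves (5). The same identity holds for $T$.

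Multiply (4) by $(-1)^{|s|+|t|}$ and sum over $s$ and $t$. By (5), the result is the number of solutions times the nonzero constant $k!\,h_k(\langle S\rangle,\langle T\rangle)$. There are at most $8^k$ triples $(s,t,I)$. ∎

## 4 Near-Linear Time via Acyclicity and Griddings

### 4.1 General Statistics

*Proof of Theorem 1.2(a).* If all queries are acyclic, apply Theorem 1.1. Suppose instead that $Q=Q(S,T)\in\mathcal Q(F)$ is not acyclic.

Two variables are adjacent in the primal graph exactly when their leaf sets intersect. A clique therefore consists of a chain of nested nodes of $S$ and a chain of nested nodes of $T$. The smallest nodes of the nonempty chains share a leaf, and the atom of that leaf contains the whole clique.

By Lemma 2.2, the primal graph must then have an induced cycle $z_1,\dots,z_\ell$ with $\ell\ge4$. Embed $C_4$ using the sets $\{z_1\}$, $\{z_2\}$, $\{z_3\}$ and $\{z_4,\dots,z_\ell\}$. An atom is a clique, so it meets the cycle in at most one vertex or in two consecutive vertices. Lemma 2.3 and Theorem 1.1 give $\#C_4\preceq\#Q\preceq F$. ∎

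### 4.2 Griddings of a Single Pattern

A *gridding* of $\sigma$ partitions its positions into nonempty intervals, the *columns*, and its values into nonempty intervals, the *rows*. Columns and rows are called *strips*. A *cell* is the set of points shared by a column and a row. The *cell graph* is the simple bipartite graph that joins a column and a row when their cell is nonempty.

Order the points of each column from left to right, and those of each row from bottom to top. The gridding is *anchored* if the first point of every strip is alone in its cell.

For a strip with points $a_1,\dots,a_r$ in this order, form the tree $(\cdots((a_1,a_2),a_3)\cdots,a_r)$. Let $S$ list these trees for the columns in order, and let $T$ list them for the rows. We call $Q(S,T)$ the *query of the gridding*. Its variables are the initial segments of strips that have at least two points.

**Lemma 4.1.** *The query $Q$ of an anchored gridding of $\sigma$ belongs to $\mathcal Q(\#\sigma)$, and Lemma 3.2 applies to it.*

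*Proof.* Let $k=|\sigma|$. The kernel $h_k$ is $1/k!$ at $\sigma$ and zero elsewhere. We have $\mathrm{pat}(w(S),w(T))=\sigma$. By (1), it suffices to show that $\mathrm{pat}(w(S^s),w(T^t))=\sigma$ forces $s=t=\emptyset$.

Exchanging children keeps every label within the positions of its column and the values of its row. If the resulting pattern is $\sigma$, then the labels have only been permuted within cells. So the first point of each strip keeps its label. But $a_1$ lies under the left child of every node of its tree, and any nonempty set of exchanges in that tree moves it away from the front. Hence $s=t=\emptyset$. ∎

**Lemma 4.2.** *If $H$ is the cell graph of any gridding of $\sigma$, then $\#H\preceq\#\sigma$.*

*Proof.* Suppose that the first point of a strip shares its cell with another point. Split it off as a new strip. The old cell remains nonempty, so this only adds a pendant vertex to the cell graph. Repeating this step, we reach an anchored gridding whose cell graph $H'$ contains $H$ as an induced subgraph. By Lemma 2.3, $\#H\preceq\#H'$.

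Take a plain instance of $\#H'$. We build an instance of the query $Q$ of the anchored gridding. Give each point the list of the edge that corresponds to its cell. The root of each strip stores the value of the corresponding vertex of $H'$, and all other nodes take a constant value. A one-point strip has no root, but its vertex lies on only one edge, and its value is forgotten.

If a cell has several points, then both of its strips have roots, so these points must choose the same record. Solutions therefore correspond bijectively. By Lemma 4.1, $\#H'\preceq\#Q\preceq\#\sigma$. ∎

### 4.3 The Eight Easy Patterns

*Proof of Theorem 1.2(b).* Suppose that for every $a$ with $2\le a\le k-2$, the first $a$ entries of $\sigma$ lie all below or all above the remaining entries. Comparing $\sigma(1)$ with $\sigma(k)$ shows that the same alternative holds for every $a$. It follows that $\sigma\in E_k$.

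Thus, if $\sigma\notin E_k$, some vertical cut leaves at least two points on each side, with neither side entirely below the other. The larger of the two minimum values is then smaller than both maximum values. A horizontal cut just above it gives four nonempty cells. By Lemma 4.2, $\#C_4\preceq\#\sigma$.

The patterns in $E_4$ are counted in time $\tilde O(n)$ in [EL21]. Let $k\ge5$ and $\sigma\in E_k$. After reversing if necessary, a copy of $\sigma$ is an increasing chain of $k-4$ points together with two pairs of prescribed types. One pair lies to the lower left of the chain and the other to its upper right.

Let $\ell(p)$ count the points to the lower left of $p$. The number of increasing pairs there is the sum of $\ell(q)$ over those points $q$. The number of decreasing pairs is $\binom{\ell(p)}2$ minus this sum. The upper right is symmetric. Dynamic programming along the chain now computes $\#\sigma$ with $O(k)$ rounds of weighted dominance sums, each taking time $\tilde O(n)$. ∎

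## 5 All Sets of Patterns via Treewidth

In this section, hidden constants in treewidth bounds are absolute. The main step is the following statement.

**Proposition 5.1.** *Every pattern of treewidth $t\ge2$ has a gridding whose cell graph has treewidth $\Omega(t/\log^c t)$, for an absolute constant $c$.*

### 5.1 Proof of Theorem 1.3

The first statement follows from Proposition 5.1 and Lemma 4.2. The algorithm for bounded treewidth is that of [BKM21].

Suppose that $\mathcal C$ has unbounded treewidth. We reduce from counting $r$-cliques in an $N$-vertex graph, which is #W[1]-hard [FG04]. Every graph of sufficiently large treewidth has the $r\times r$ grid as a minor [RS86]. By Proposition 5.1, we can therefore enumerate $\mathcal C$ until we find a pattern $\sigma$ with a cell graph $H$ that has this minor. The time for this search depends only on $r$.

Embed $K_r$ in $H$ by letting $\beta(i)$ be the union of the branch sets in row $i$ and column $i$ of the grid. These sets are connected and pairwise intersecting, and each atom sees at most four vertices. Lemma 2.3 gives a plain instance of $\#H$ with at most $N^4$ records per atom, whose count is $r!$ times the number of $r$-cliques.

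The constructions in Lemmas 4.2 and 3.2 are uniform in $\sigma$. They solve this instance with at most $8^{|\sigma|}$ calls to $\#\sigma$, in time $f(r)N^{O(1)}$ for a computable $f$. ∎

### 5.2 Deleting Edges While Keeping Treewidth

To build a gridding, we will need to cut certain long paths into short pieces. The next lemma does this by rerouting each deleted edge around a cycle. It combines Jaeger's argument with three spanning trees [Jae79] and a short-cycle argument of the kind used for low-congestion cycle covers [PY19].

**Lemma 5.2.** *Let $K$ be a 3-edge-connected cubic graph on $\nu$ vertices. Put $r=\lceil\log_2\nu\rceil+1$, $b=2r+4$ and $w=3rb$. For any disjoint sets $W_1,\dots,W_q$ of $w$ edges each, there is a set $D$ consisting of one edge from each $W_i$ such that*
$$\mathrm{tw}(K)+1\le(1+2rb)\,\big(\mathrm{tw}(K-D)+1\big).$$

*Proof.* We use two classical theorems; see [Sch03]. By the theorem of Tutte and Nash-Williams, a 6-edge-connected multigraph has three edge-disjoint spanning trees. By Rado's theorem, a family of sets in a matroid has an independent system of distinct representatives if every $j$ of its members have a union of rank at least $j$.

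**A spanning tree that avoids many edges.** Doubling all edges shows that $K$ has three spanning trees with no edge common to all three. Their complements cover $E(K)$. Hence every edge set $X$ has rank at least $|X|/3$ in the cographic matroid, whose independent sets are those whose deletion leaves $K$ connected.

Apply Rado's theorem to the family with $rb$ copies of each $W_i$. We obtain a spanning tree $\Upsilon$ that avoids $rb$ edges of each $W_i$. Divide these edges into $r$ *batches* of size $b$.

**One round.** We choose $D$ in $r$ rounds. Call $W_i$ *served* once one of its edges has been put in $D$. Suppose that $a\ge1$ sets are unserved at the start of a round. Take a fresh batch from each of them. These $ab$ edges have $2ab$ endpoints, counted with multiplicity, and at most two are at any vertex.

Root $\Upsilon$ at a leaf, and repeatedly detach a lowest subtree that holds at least $2b$ endpoints. Every resulting piece, including the remainder, holds at most $4b$ endpoints. At most $a$ pieces hold any. Contracting these pieces turns the batch edges into a multigraph on at most $a\le\nu$ vertices.

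Any $2a$ edges of this multigraph contain a subgraph of minimum degree at least 3. They therefore contain a cycle of length at most $2r$, where loops and pairs of parallel edges count as cycles.

While fewer than $a/2$ sets have been served in this round, do the following. Find such a cycle among the batch edges that belong to unserved sets and lie on no earlier cycle. This is possible because at least $(a/2)b-(a/2)2r=2a$ edges are available. Put one edge $e$ of the cycle in $D$. Lift the cycle to $K$ through the pieces, and remove $e$ to obtain a path $P_e$ between the ends of $e$.

**Conclusion.** Each round at least halves the number of unserved sets, so $r$ rounds serve all of them. The cycles share no batch edges and $\Upsilon$ avoids $D$, so each $P_e$ lies in $K-D$. A cycle through a piece uses two of its endpoints. Hence each vertex lies on at most $2b$ paths per round, and on at most $2rb$ paths in total.

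Take an optimal tree decomposition of $K-D$. For each $e\in D$, add one fixed end of $e$ to every bag that meets $P_e$ in the original decomposition. These bags form a subtree that includes all bags containing either end of $e$. The result is a tree decomposition of $K$, and bag sizes grow by a factor of at most $1+2rb$. ∎

### 5.3 Proof of Proposition 5.1

We may assume that $t$ is large. Let $G$ consist of two paths $x_1\cdots x_k$ and $y_1\cdots y_k$, whose edges we call *axis edges*, together with the matching $\{x_iy_{\sigma(i)}\}$. Contracting the matching gives the incidence graph, so $\mathrm{tw}(G)\ge t$. If we instead delete some axis edges and contract all other axis edges, we obtain the cell graph of a gridding, up to parallel edges.

Chekuri and Chuzhoy [CC15] proved that every graph of treewidth at least $t$ has a topological minor with maximum degree 3, with $t^{O(1)}$ vertices, and with treewidth $t'=\Omega(t/\mathrm{polylog}\,t)$. Apply this to $G$. Among the simple topological minors of the resulting graph that have treewidth at least $t'$, choose one, $K$, with the fewest vertices.

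The graph $K$ is 3-connected. Otherwise, take a separation of minimum order, which is at most 2, and make its separator a clique on both sides. Both sides are smaller topological minors of $K$, and one of them has treewidth at least $t'$, a contradiction. In particular, $K$ is cubic and 3-edge-connected.

Fix a subdivision of $K$ in $G$. Call an edge of $K$ *axial* if its path in $G$ uses only axis edges. The axial edges form vertex-disjoint paths in $K$. Divide each such path into consecutive blocks of $w=O(\log^2t)$ edges, leaving fewer than $w$ edges at the end. Apply Lemma 5.2 to these blocks to obtain $D$.

In $K-D$, every path of axial edges has at most $2w$ vertices. Let $K^*$ be obtained from $K-D$ by contracting all axial edges. Then
$$t'+1\le(1+2rb)\big(\mathrm{tw}(K-D)+1\big)\le 2w(1+2rb)\big(\mathrm{tw}(K^*)+1\big),$$
so $\mathrm{tw}(K^*)=\Omega(t'/\log^4t)$.

Finally, contract the axis edges of $G$ that lie in the subdivision of $K-D$, and delete all other axis edges. The path of every non-axial edge retains a matching edge. The resulting cell graph therefore has $K^*$ as a minor. ∎

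## 6 All 5-Patterns and 6-Patterns via Degree Splitting

By Theorem 1.1, the upper bounds in Theorem 1.4 follow once we can count all forest queries with at most five leaves in time $\tilde O(m^{5/3})$, and those with six leaves in time $\tilde O(m^{7/4})$. Section 6.1 classifies these queries, Section 6.2 counts them, and Section 6.3 proves the lower bounds.

### 6.1 Reduced Queries

By adding nodes with constant values, we may assume that $S$ and $T$ are single trees. Let $X_i$ and $Y_i$ be the parents of leaf $i$ in $S$ and $T$, viewed as sets of leaves.

If $X_i\cap Y_i$ contains a leaf $j\ne i$, we absorb atom $i$ into atom $j$. In each tree, the former parent of $i$ is then merged with its remaining child into one variable, or forgotten if that child is a leaf. The result is a forest query with one leaf fewer. Queries with one leaf are trivial. So it suffices to treat *reduced* queries, those with $X_i\cap Y_i=\{i\}$ for all $i$.

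In a reduced query no leaf is a child of a root. Thus both *sides* of each root have at least two leaves, and $k\ge4$.

A *cherry* is a node with exactly two leaves, and a *comb* is a subtree with exactly one cherry. Every subtree with two or three leaves is a comb. If $i,j$ lie in a comb of $S$, then $j\in X_i$ or $i\in X_j$. Consequently, in a reduced query:

$(*)$ *No cherry of one tree is contained in a comb of the other.*

Call a query *circular* if its leaves can be placed on a circle so that every node is an arc. Call it a *theta query* if its leaves can be named $a_1,a_2,a_3,b_1,b_2,b_3$ so that its non-root nodes are as follows.

- One tree has $A=\{a_1,a_2,a_3\}$ and $B=\{b_1,b_2,b_3\}$, with cherries $A'\subset A$ and $B'\subset B$.
- The other has cherries $W_i=\{a_i,b_i\}$ for $i=1,2,3$, and a node $Y$ that is the union of two of them.

**Lemma 6.1.** *A reduced query with at most six leaves is circular or is a theta query.*

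*Proof.* We write a tree by listing its two sides, and we ignore the order of children. For $k=4$, the cherries form two disjoint perfect matchings, whose union is the required circle.

For $k=5$, let $S=(12)\mid(3(45))$. By $(*)$, the three-leaf side of $T$ contains neither $\{1,2\}$ nor $\{4,5\}$. By symmetry it is $\{1,3,4\}$. Since $4\in X_3$, we need $4\notin Y_3$, so its cherry is $\{1,3\}$. The circle is $1,2,5,4,3$.

For $k=6$, each tree has a four-leaf comb as a side, or has three cherries, or has two three-leaf sides.

*One tree has a four-leaf comb.* Say $S=(12)\mid(3(4(56)))$. Then $Y_3\subseteq\{1,2,3\}$, and by $(*)$ and symmetry $Y_3=\{1,3\}$. By $(*)$, every cherry of $T$ contains 1 or 2. So $T$ has exactly two cherries, and both of its sides are combs. By $(*)$ again, 5 and 6 are on different sides, say 5 with $\{1,3\}$ and 6 with 2. Since $Y_4$ avoids 5 and 6, the tree $T$ is $(((13)4)5)\mid(26)$ or $((13)5)\mid((24)6)$. The respective circles are $1,3,4,5,6,2$ and $1,3,5,6,4,2$.

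*Both trees have three cherries.* Two disjoint perfect matchings on six leaves form a 6-cycle. Each four-leaf node is the complement of a cherry, so it is an arc of this cycle.

*Both trees have three-leaf sides.* By $(*)$ the sides differ. Let them be $\{1,2,3\},\{4,5,6\}$ in $S$ and $\{1,2,4\},\{3,5,6\}$ in $T$. The pair $\{1,2\}$ is not a cherry. Leaf 1 lies in some cherry, since otherwise $2\in X_1\cap Y_1$, and the same holds for leaf 2. By symmetry, $\{1,3\}$ is a cherry of $S$ and $\{2,4\}$ is a cherry of $T$. Likewise we may take $\{4,5\}$ in $S$ and $\{3,6\}$ in $T$. The circle is $3,1,2,4,5,6$.

*One tree has three-leaf sides and the other has three cherries.* By $(*)$, each of the three cherries meets both sides. This is a theta query. ∎

### 6.2 Algorithms

The *degree* of a value of a variable is the number of records that contain it. To *fix* a variable means to go through its values one at a time, keeping only the records that agree with the current value.

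The first algorithm is the degree split of Alon, Yuster and Zwick [AYZ97].

**Lemma 6.2.** *A circular query with $4\le k\le6$ leaves can be counted in time $\tilde O(m^{5/3})$.*

*Proof.* Since all nodes are arcs, it suffices that consecutive records agree. Treating the variables shared by two consecutive atoms as one variable gives an instance of $\#C_k$.

Call a value *heavy* if its degree exceeds $m^{1/3}$. There are $O(m^{2/3})$ heavy values. Classify the solutions that use one by the first variable with a heavy value. Fixing that variable, and restricting the earlier ones to non-heavy values, leaves an acyclic query. This costs $\tilde O(m)$ per heavy value.

For the other solutions, cut the cycle into two paths with at most three edges each. Each path has at most $m\cdot m^{2/3}$ solutions without heavy values. List them, total their weights by the values at the two ends, and combine the two tables. ∎

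**Lemma 6.3.** *A theta query can be counted in time $\tilde O(m^{7/4})$.*

*Proof.* The roots lie in all atoms. Their values split the instance into independent instances of total size $m$, so we may ignore the roots. We also append to the value of each node the values of its ancestors. Then $A'$ determines $A$, and $B'$ determines $B$.

Put $\Delta=m^{1/4}$, so that the target time is $\tilde O(m\Delta^3)$. Compute all degrees once. By restricting the lists, partition the solutions into $O(\log^2m)$ classes. Within a class:

- the values of $A$ have degrees in a range $[d_A,2d_A)$, and those of $B$ in a range $[d_B,2d_B)$;
- for each of $A'$ and $B'$, either all values have degree above $\Delta$, or none does.

In particular, $A$ has at most $m/d_A$ values and $B$ has at most $m/d_B$ values.

Suppose that the degrees of $A'$ exceed $\Delta$. Fix $A'$, and with it $A$, in at most $\Delta^3$ ways. Absorb each $a_i$ into $b_i$. The remaining query on $b_1,b_2,b_3$ is acyclic, so each value costs $\tilde O(m)$. The case of $B'$ is symmetric.

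We may now assume that all degrees of $A'$ and $B'$ are at most $\Delta$. By symmetry, let $d_A\ge d_B$ and $A'=\{a_1,a_2\}$. There are at most $m\Delta$ consistent pairs of records for $(a_1,a_2)$.

**Case 1: $d_A\le\Delta^2$.** List the consistent triples for $(a_1,a_2,a_3)$ and those for $(b_1,b_2,b_3)$. There are $O(m\Delta d_A)$ and $O(m\Delta d_B)$ of them. Total the weights of each list by $(W_1,W_2,W_3)$ and combine the tables.

**Case 2: $d_A>\Delta^2$, and either $B'=\{b_1,b_2\}$ or $d_A\ge\Delta d_B$.** Fix $A$. Absorb $a_3$ into $b_3$ and forget $W_3$. A consistent pair for $(b_1,b_2)$ determines $B$, $B'$ and $Y$, so we can look up the total weight of the matching records of $b_3$. List these pairs and the pairs for $(a_1,a_2)$, and combine them by $(W_1,W_2)$.

The pairs for $(a_1,a_2)$ cost $\tilde O(m\Delta)$ over all values of $A$. If $B'=\{b_1,b_2\}$, the rest costs $\tilde O((m/d_A)\cdot m\Delta)$. If $d_A\ge\Delta d_B$, it costs $\tilde O((m/d_A)\cdot md_B)$. Both bounds are $\tilde O(m\Delta^3)$.

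In the remaining cases $d_A<\Delta d_B$, and by symmetry $B'=\{b_2,b_3\}$. We index the lists by $A$ and $B$. For given values of both, the $O(d_A)$ relevant records can then be retrieved in time $\tilde O(d_A)$.

**Case 3: $d_B\ge\Delta^2$.** Fix $A$ and $B$. Absorb $b_1$ into $a_1$ and $a_3$ into $b_3$. List the $O(d_A\Delta)$ consistent pairs for $(a_1,a_2)$ and for $(b_2,b_3)$, and combine them by their shared variables. Up to logarithmic factors, the total time is
$$\frac m{d_A}\cdot\frac m{d_B}\cdot d_A\Delta\le m\Delta^3 .$$

**Case 4: $d_B<\Delta^2$.** Let $Z=(A,Y)$ if $W_3\subset Y$, and let $Z=A$ otherwise. Thus $Z$ consists of the variables that $a_3$ shares with $a_1$ or $a_2$. Split the list of $a_3$ into two parts, and count the solutions for each part.

The first part holds the records whose $Z$-value occurs at most $\Delta^2$ times in this list. Every pair for $(a_1,a_2)$ determines $Z$, so it extends to at most $\Delta^2$ triples. Since also $d_B<\Delta^2$, the method of Case 1 takes time $\tilde O(m\Delta^3)$.

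The second part has at most $m/\Delta^2=\Delta^2$ values of $Z$. Fix $Z$ and $B$. If $Y$ has not been fixed, then $Y=W_1\cup W_2$. So every remaining variable is an interval in the order $b_1,a_1,a_2,b_2,b_3,a_3$, and the query is acyclic. Up to logarithmic factors, the total time is
$$\Delta^2\cdot\frac m{d_B}\cdot d_A\le m\Delta^3 .$$
This covers all cases. ∎

### 6.3 Proof of Theorem 1.4

The upper bounds follow from Theorem 1.1 and Lemmas 6.1–6.3.

For the lower bounds, we name the points of a pattern by their values, and abbreviate a set such as $\{1,3\}$ to $13$. We specify an embedding by listing, for each clique vertex, the atoms that see it. Each listed set is the union of a connected family of nodes.

Grid $31254$ with columns $31\mid254$ and rows $12\mid345$. This gridding is anchored, and its query has the nodes $13,\,25,\,245,\,12,\,34,\,345$. Embed $K_5$ using
$$13\cup12,\qquad 12\cup25,\qquad 245,\qquad 345,\qquad 34\cup13 .$$
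These sets intersect pairwise, and each point lies in three of them. By Lemmas 2.3, 4.1 and 3.2, counting 5-cliques reduces in time $\tilde O(N^3)$ to $O(1)$ evaluations of $\#31254$ with $n=O(N^3)$.

Grid $135246$ with columns $135\mid246$ and rows $12\mid34\mid56$. Every cell has one point, so the gridding is anchored. Its query has the nodes $13,\,135,\,24,\,246,\,12,\,34,\,56$. Embed $K_7$ using
$$135,\qquad135,\qquad13\cup12,\qquad12\cup246,\qquad34,\qquad246\cup56,\qquad246\cup56 .$$
These sets intersect pairwise, and each point lies in at most four of them. So counting 7-cliques reduces in time $\tilde O(N^4)$ to $O(1)$ evaluations of $\#135246$ with $n=O(N^4)$. Substituting these values of $n$ gives the stated bounds. ∎
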